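\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,geometry,enumitem}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{claim}{Claim}
\theoremstyle{definition}
\newtheorem{defin}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\eps}{\varepsilon}
\newcommand{\E}{\mathbb{E}}
\newcommand{\pr}{\mathbb{P}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eul}{\mathrm{e}}
\newcommand{\In}{\subseteq}
\newcommand{\sm}{\setminus}
\DeclareMathOperator{\diag}{diag}

\title[The order of the decomposition threshold]{Designs in hypergraphs of large minimum degree:\\ the order of the decomposition threshold}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that for every $r\ge3$, the minimum degree threshold for decomposing an $r$-uniform hypergraph into cliques of order $f$ is $1-\Theta_r(\log f/f^{r-1})$. So the degree condition in the hypergraph Nash-Williams conjecture of Glock, K\"uhn and Osthus is sufficient, and it can even be relaxed by a logarithmic factor. The upper bound holds for all weakly regular hypergraphs on $f$ vertices. We obtain the same order for clique factors, which answers a question of Lo and Markstr\"om.

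The main ingredient is a random independent set in an uncrowded hypergraph which has the density given by the theorem of Ajtai, Koml\'os, Pintz, Spencer and Szemer\'edi, and which contains all independent $r$-sets with almost exactly the same probability.
\end{abstract}

\maketitle

\section{Introduction}

A Steiner system is a partition of the edges of a complete hypergraph into cliques of a given order. In this paper we determine, up to a constant factor, how far the minimum degree of the host hypergraph can drop before such a partition may cease to exist.

\subsection{Background}
An \emph{$r$-graph} is a hypergraph whose edges all have size $r$, and $K_f^{(r)}$ is the complete $r$-graph on $f$ vertices. The \emph{degree} of a vertex set is the number of edges containing it. We write $\delta(G)$ and $\Delta(G)$ for the least and the greatest degree of an $(r-1)$-set in an $r$-graph $G$. Given a non-empty $r$-graph $F$, an \emph{$F$-decomposition} of $G$ is a partition of its edges into copies of $F$. For one to exist, $G$ has to be \emph{$F$-divisible}: for $0\le i<r$, the degree of each $i$-set in $G$ must be a multiple of the greatest common divisor of the degrees of the $i$-sets in $F$. The \emph{decomposition threshold} $\delta_F$ is the infimum of those $\delta$ for which every sufficiently large $F$-divisible $G$ with $\delta(G)\ge\delta|V(G)|$ has an $F$-decomposition.

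For graphs, Delcourt and Postle~\cite{DP} proved the conjecture of Nash-Williams, which gives $\delta_{K_3}=3/4$, and it follows from \cite{GKLMO,Mo} that $1-\delta_{K_f}$ has order $1/f$. For $r\ge3$, Keevash's proof of the existence of designs~\cite{Ke} gives $\delta_{K_f^{(r)}}<1$. Glock, K\"uhn, Lo and Osthus~\cite{GKLO} extended this to every $F$. They also obtained a polynomial bound if $F$ is \emph{weakly regular}, meaning that for each $i<r$ all $i$-sets of positive degree have the same degree. For such $F$ on $f$ vertices, they showed that $\delta_F\le1-\Omega_r(f^{-2r})$. In the other direction, they used a construction from~\cite{KMV} to find, for arbitrarily large $n$, a $K_f^{(r)}$-free $r$-graph $G$ on $n$ vertices with
\begin{equation}\label{eq:lower}
\delta(G)\ge\Big(1-b_r\frac{\log f}{f^{r-1}}\Big)n,
\end{equation}
where $b_r$ depends only on $r$. Lo and Zhao~\cite{LZ} proved that this is the right order for the appearance of a single clique.

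Glock, K\"uhn and Osthus~\cite[Conjecture~4.4]{GKO} conjectured that $\delta_{K_f^{(r)}}=1-\Theta_r(f^{-(r-1)})$. This is known as the hypergraph Nash-Williams conjecture. The best bound so far is $1-\Omega_{r,\eps}(f^{-(r-1+\eps)})$ for every $\eps>0$. It was proved for fractional decompositions by Delcourt, Lesgourgues and Postle~\cite{DLP}, and transferred to decompositions by Henderson and Postle~\cite{HP}.

\subsection{$F$-decompositions in hypergraphs of large minimum degree}
Our main result matches~\eqref{eq:lower}.

\begin{theorem}\label{thm:main}
For every $r\ge3$ there exists $c>0$ such that the following holds for all $f>r$ and all $n\ge n_0(f)$. Let $F$ be a weakly regular $r$-graph on $f$ vertices, and let $G$ be an $F$-divisible $r$-graph on $n$ vertices with
\begin{equation}\label{eq:degree}
\delta(G)\ge\Big(1-c\,\frac{\log f}{f^{r-1}}\Big)n.
\end{equation}
Then $G$ has an $F$-decomposition.
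\end{theorem}

\begin{cor}\label{cor:threshold}
For all $f>r\ge3$, we have $\delta_{K_f^{(r)}}=1-\Theta_r(\log f/f^{r-1})$.
\end{cor}

Thus the upper bound on the threshold conjectured in~\cite{GKO} is true, while the matching lower bound is false.

\subsection{Factors and further results}
Lo and Markstr\"om~\cite[Question~1.7]{LM} asked for the order of the minimum degree which forces a $K_f^{(r)}$-factor, that is, a partition of the vertex set into cliques of order $f$. In particular, they asked whether it involves a factor $\log f$ when $r=3$. Delcourt, Henderson, Lesgourgues and Postle~\cite{DHLP} recently showed that \eqref{eq:degree} suffices if $\log f$ is replaced by $(\log f)^{1-1/(r-1)}$. The case $s=1$ of the next result closes the remaining gap. By~\eqref{eq:lower}, the result is optimal up to the value of $c$ for every $s$.

\begin{theorem}\label{thm:factor}
For every $r\ge3$ there exists $c>0$ such that the following holds for all $1\le s<r<f$ and all $n\ge n_0(f)$ for which $K_n^{(s)}$ is $K_f^{(s)}$-divisible. Every $r$-graph $G$ on $n$ vertices which satisfies \eqref{eq:degree} contains a collection of copies of $K_f^{(r)}$ covering each $s$-set of vertices exactly once.
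\end{theorem}

We add two results with short proofs. For $r$-graphs $F$ which are not weakly regular, the lower bound on $1-\delta_F$ in~\cite{GKLO} is exponentially small in $f!$. It can be made polynomial.

\begin{cor}\label{cor:arbitrary}
There is an absolute constant $C$ such that $\delta_F\le1-\Omega_r(f^{-Cr^2})$ for every $r$-graph $F$ on $f>r\ge3$ vertices.
\end{cor}

We do not know whether Theorem~\ref{thm:main} itself holds without weak regularity. Finally, for graphs we improve the constant in Montgomery's bound $1-1/(100f)$ from~\cite{Mo}.

\begin{theorem}\label{thm:graphs}
We have $\delta_{K_f}\le1-(1-o(1))/(\eul f)$ as $f\to\infty$.
\end{theorem}

\subsection{Outline of the paper}
Section~\ref{sec:notation} fixes the notation and Section~\ref{sec:sketch} sketches the argument. In Section~\ref{sec:super} we state Theorem~\ref{thm:super}, which says that the cliques of $G$ form a supercomplex in the sense of~\cite{GKLO}. Section~\ref{sec:tools} collects tools. We construct the random independent set in Sections~\ref{sec:thinning} and~\ref{sec:uncrowded}, and study random samples of the complement of $G$ in Section~\ref{sec:sample}. All the above results are deduced in Section~\ref{sec:proofs}.

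\section{Notation}\label{sec:notation}

\subsection{Hypergraphs and complexes}
We identify a hypergraph with its set of edges, write $[N]:=\{1,\dots,N\}$, and abbreviate $e\sm\{v\}$ to $e-v$. A vertex set is \emph{independent} if it contains no edge. A family of sets is \emph{connected}, or a \emph{tree}, if its bipartite incidence graph has that property. A \emph{cycle of length $\ell$} is a cycle of length $2\ell$ in the incidence graph.

An $r$-graph is \emph{uncrowded} if it has no cycle of length at most four. In its incidence graph, distinct non-backtracking walks of length at most four from the same starting point have distinct ends. In particular, two vertices lie in at most one common edge, and at most one further vertex is joined to them by two different edges. A \emph{star forest} is an $r$-graph in which each edge has at most one vertex of degree greater than one.

A \emph{complex} $K$ is a hypergraph closed under taking subsets, and $K^{(j)}$ is the family of its $j$-sets. For $B\In K$, let $K_B$ be the complex on $V(K)\sm\bigcup B$ formed by all $S$ such that $S\cup b\in K$ for every $b\in B$. For an $r$-graph $G$, the complex $G^{\leftrightarrow}$ consists of all vertex sets whose $r$-subsets are all edges of $G$. These are the independent sets of the complement of $G$.

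\subsection{Parameters}
Fix $r\ge3$, let $\beta:=1/(60r)$, and let $\gamma>0$ be small in terms of $r$. The integer $N$ is always large in terms of $r$ and $\gamma$, and we put
\begin{equation}\label{eq:p}
p:=\Big(\frac{\gamma\log N}{2^{r+1}N^\beta}\Big)^{1/(r-1)},\qquad \bar p:=N^\gamma p.
\end{equation}
Note that $N^{-\beta}\le p\le N^{-\beta/r}$. We write $a\lesssim b$ if $a\le N^{C\gamma}b$, where $C$ depends on $r$ but not on $\gamma$. If this notation appears in the hypothesis of a lemma, the constants in its proof may depend on those in the hypothesis. Only finitely many such constants arise, and we choose $\gamma$ so that $N^{C\gamma}\le p^{-1/10}$ for all of them.

An event holds \emph{with very high probability (wvhp)} if it fails with probability $N^{-\omega(1)}$. All such bounds are uniform in the hypergraphs and sets concerned. We write $a=b\pm d$ for $|a-b|\le d$, and $\|\cdot\|$ for the spectral norm. Hierarchies such as $1/n\ll\eps\ll\xi$ mean that each constant is sufficiently small in terms of those to its right.

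\section{Outline of the methods}\label{sec:sketch}

Let $H$ be the complement of $G$. We look for a random independent set of $H$, of size at least $2f$, which contains all edges of $G$ with the same probability up to a relative error of about $f^{-2r}$. Such an error can be corrected, which gives a fractional decomposition. Our construction also works in common links, and then the main theorem of~\cite{GKLO} turns fractional decompositions into decompositions.

\subsection{Sampling}
As in~\cite{DLP}, we first pass to a random set of $N$ vertices, where $N$ depends only on $f$ and $r$. We also use the idea from~\cite{DLP} that the edges of a matching can be avoided at the cost of halving the set, without favouring any independent $r$-set. This extends to star forests. We take $N$ polynomially larger than $f$, so that $pN$ has order $f$, and show that the sample is uncrowded apart from boundedly many star forests.

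\subsection{The process}
In the uncrowded part we visit the vertices in order and select each with a probability given by a product of martingale factors. This produces an independent set $X$ of density about $p$, which is the order in the theorem of Ajtai, Koml\'os, Pintz, Spencer and Szemer\'edi~\cite{AKPSS}. Weighted sequential processes of this kind were introduced by Martinsson and Steiner~\cite{MS} and developed for hypergraphs in~\cite{Dh,DLMVY,YZ}, in order to bound the probabilities of single vertices from below. We need precise probabilities for $r$-sets.

\subsection{Thinning}
The process may favour some sets $R$ over others, but an explicit factor $\Phi(R)$, which depends on the run of the process, cancels the bias. So we seek a random subset of $X$ which contains each $R$ with probability $2^{-|R|}\Phi(R)$. We obtain it from random retention probabilities with prescribed joint cumulants. Cumulants of order at least three only require degree bounds. Covariances require a bound on a spectral norm, and this holds because of cancellation which is available when $r\ge3$.

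\section{Decompositions of supercomplexes}\label{sec:super}

The following is a slightly more restrictive form of \cite[Definitions~4.1 and~4.3]{GKLO}, where \ref{C3} is only required within a vertex set of linear size.

\begin{defin}
Let $0\le k<m$. A complex $K$ on $n$ vertices is an \emph{$(\eps,\xi,m,k)$-complex} if there are $Y\In K^{(m)}$ and $d\ge\xi$ such that
\begin{enumerate}[label=(C\arabic*)]
\item\label{C1} each $e\in K^{(k)}$ lies in $(d\pm\eps)n^{m-k}$ members of $Y$;
\item\label{C2} each $e\in K^{(k)}$ lies in at least $\xi n^m$ members of $K^{(m+k)}$ whose $m$-subsets are all in $Y$;
\item\label{C3} each $k$-set $e\In V(K)$ lies in at least $\xi n^{m-k}$ $m$-sets whose other $k$-subsets are all in $K$.
\end{enumerate}
It is an \emph{$(\eps,\xi,f,s)$-supercomplex} if $K_B$ is an $(\eps,\xi,f-i,s-i)$-complex whenever $0\le i\le s$, $B\In K^{(i)}$ and $1\le|B|\le2^i$.
\end{defin}

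For $k=0$, conditions \ref{C1}--\ref{C3} hold as soon as $|K^{(m)}|\ge\xi n^m$.

\begin{theorem}[{\cite[Theorem~4.7]{GKLO}}]\label{thm:GKLO}
Let $1/n\ll\eps\ll\xi,1/f$ and $1\le s<f$. Let $F$ be a weakly regular $s$-graph on $f$ vertices, and let $K$ be an $(\eps,\xi,f,s)$-supercomplex on $n$ vertices. If $K^{(s)}$ is $F$-divisible, then it has an $F$-decomposition in which the vertex set of each copy of $F$ belongs to $K$.
\end{theorem}

Theorems~\ref{thm:main} and~\ref{thm:factor} therefore reduce to the following statement.

\begin{theorem}[Main complex theorem]\label{thm:super}
For every $r\ge3$ there exists $c>0$ such that the following holds whenever $1\le s\le r<f$ and $1/n\ll\eps\ll\xi\ll1/f$. If an $r$-graph $G$ on $n$ vertices satisfies \eqref{eq:degree}, then $G^\leftrightarrow$ is an $(\eps,\xi,f,s)$-supercomplex.
\end{theorem}

\section{Tools}\label{sec:tools}

\subsection{Probabilistic tools}
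We use the inequalities of Chernoff, Azuma and McDiarmid in their standard forms. We also use hypercontractivity (see \cite[Chapter~9]{OD}): a multilinear polynomial $h$ of degree at most $r$ in independent uniform signs satisfies $\E|h|^\ell\le(\ell^r\,\E h^2)^{\ell/2}$ for $\ell\ge2$.

\begin{lemma}\label{lem:freedman}
Let $z_1,\dots,z_N\in[-1,1]$ be martingale differences with conditional variances at most $2\bar p$, and let $B_v$ be an $N\times N$ matrix which is determined before step $v$. For any fixed $t>0$, wvhp the following implication holds. If
\[
\max_v\|B_v\|^2,\qquad \bar p\Big\|\sum_vB_vB_v^{\top}\Big\|,\qquad \bar p\Big\|\sum_vB_v^{\top}B_v\Big\|
\]
are all at most $t^2$, then $\|\sum_vz_vB_v\|\le t\log^2N$.
\end{lemma}

\begin{proof}
Replace $B_v$ by $0$ whenever $\|B_v\|>t$. The matrix Freedman inequality \cite[Corollary~1.3]{Tr} then bounds the probability of failure by $2N\exp\big(-\frac{u^2/2}{2t^2+tu/3}\big)$, where $u=t\log^2N$.
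\end{proof}

Recall that the joint cumulants of a random vector $\zeta$ are defined by requiring that $\E\prod_{v\in S}\zeta_v$ is the sum, over all partitions of $S$, of the product of the cumulants of the parts. They are multilinear and add up when independent vectors are added. They vanish if the variables split into two non-empty groups which are independent of each other. We only consider cumulants of distinct coordinates.

\subsection{Avoiding star forests}
For matchings of $r$-sets, the distribution below is the one used in~\cite{DLP}.

\begin{lemma}\label{lem:parity}
Let $J$ be a star forest, or a matching whose edges have size at least two. There is a random independent set $Y$ of $J$ such that $\pr(R\In Y)=2^{-|R|}$ for every independent set $R$ with $|R|\le r$. Moreover, each fixed $I\In V(J)$ satisfies $|I\cap Y|\ge|I|/5$ with probability $1-\eul^{-\Omega(|I|)}$.
\end{lemma}

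\begin{proof}
Choose $g\in\{-1,1\}^{V(J)}$ uniformly subject to $\prod_{v\in e}g_v=-1$ for all $e\in J$. This is possible since each edge has a vertex of degree one. The set $Y:=\{v:g_v=1\}$ is independent, and
\[
\pr(R\In Y)=2^{-|R|}\sum_{S\In R}\E\prod_{v\in S}g_v.
\]
The term of $S$ vanishes unless $S$ is a symmetric difference of edges. A non-empty set of this form contains an edge or has size at least $2(r-1)>r$. So only $S=\emptyset$ contributes.

Every edge has two vertices of degree one. Split $V(J)$ into two parts so as to separate such a pair in each edge. Within either part the signs are independent and uniform. Now apply Chernoff's bound in a part which contains at least half of $I$.
\end{proof}

\subsection{Correcting small errors}
The next lemma adapts the proof of the Boost lemma of~\cite{GKLO}. It uses the edge-gadgets of \cite{BKLMO} (see \cite[Proposition~6.2]{GKLO}): if $1\le k<m$, $|J|=m+k$ and $e\in\binom Jk$, then there is a function $\psi_{e,J}$ on $\binom Jm$ such that $|\psi_{e,J}|\le2^kk!$ and $\sum_{Z\supseteq e'}\psi_{e,J}(Z)=\one_{e'=e}$ for all $e'\in\binom Jk$.

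\begin{lemma}\label{lem:correct}
Let $1\le k<m$, $\lambda>0$ and $0<\tau\le(2m)^{-2k}/4$. Let $K$ be a complex on $n$ vertices, and let $I$ be a random member of $K$ such that
\[
\pr(e\In I,\ |I|\ge m+k)=(1\pm\tau)\lambda\quad\text{for all }e\in K^{(k)}.
\]
Then there is $\psi\colon K^{(m)}\to\mathbb R$ with $\sum_{Z\supseteq e}\psi(Z)=1$ for all $e\in K^{(k)}$ and
\[
\tau n^{k-m}\le\psi\le\tau n^{k-m}+2n^k\lambda^{-1}\max_{|J|=m+k}\pr(J\In I).
\]
\end{lemma}

\begin{proof}
For $J\in K^{(m+k)}$, let $\mu(J):=\lambda^{-1}\E\big[\one_{J\In I}/\binom{|I|-k}{m}\big]$. Then $\mu_e:=\sum_{J\supseteq e}\mu(J)=1\pm\tau$ for all $e\in K^{(k)}$. Given numbers $c_e$, put
\[
\psi(Z):=\tau n^{k-m}+\sum_{J\supseteq Z}\mu(J)\bigg[\binom mk^{-1}+\sum_{e\in\binom Jk}c_e\psi_{e,J}(Z)\bigg].
\]
We have $\sum_{Z\supseteq e}\psi(Z)=\tau_e+(1+c_e)\mu_e$, where $\tau_e\in[0,\tau]$ comes from the first term. Choose $c_e$ to make this equal to $1$. Then $|c_e|\le4\tau$, so the sum inside the square bracket is at most $4\tau(4m)^k\le m^{-k}$ in absolute value. Hence the bracket lies in $[0,2]$, which gives both bounds.
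\end{proof}

\section{Thinning}\label{sec:thinning}

Let $X$ be a set of size at most $N$. For a real function $\theta$ on the sets $T\In X$ with $2\le|T|\le r$, let
\[
d_1(\theta):=\max_v\sum_{T\ni v}|\theta(T)|,\qquad d_2(\theta):=\max_{u\ne v}\sum_{T\ni u,v}|\theta(T)|.
\]
We call $\theta$ \emph{tame} if $d_1(\theta)\lesssim1$ and $d_2(\theta)\lesssim p$, and \emph{negligible} if $d_1(\theta)\lesssim p$. Note that $|\theta|\le d_2(\theta)$. The aim of this section is to prove the following lemma.

\begin{lemma}[Thinning lemma]\label{lem:thin}
Let $\sqrt N\le|X|\le N$, let $\theta_0$ be tame, and put $\Phi(R):=\exp\sum_{T\In R}\theta_0(T)$ for $R\In X$ with $|R|\le r$. Let $M$ be the matrix with zero diagonal and $M_{uv}:=\Phi(\{u,v\})-1$ for distinct $u,v\in X$. Suppose that $\|M\|\lesssim p^{1/2}$. Then there is a random set $I\In X$ such that wvhp $|I|\ge|X|/5$, and such that
\[
\pr(R\In I)=2^{-|R|}\Phi(R)\pm N^{-\omega(1)}\quad\text{for all }R\In X\text{ with }|R|\le r.
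\]
\end{lemma}

We need one counting estimate. The \emph{weight} of a family $\cT$ with respect to $\theta$ is $\prod_{T\in\cT}|\theta(T)|$.

\begin{prop}\label{prop:connected}
Let $\theta$ be tame and let $v,v'\in X$ be distinct. The connected families of at most $2^r$ sets which cover $v$ have total weight $\lesssim1$. Those among them which also cover $v'$, or which are not trees, have total weight $\lesssim p$.
\end{prop}

\begin{proof}
List such a family as $T_1,T_2,\dots$ so that $v\in T_1$ and each later set meets an earlier one. Given its predecessors, $T_i$ contains one of boundedly many known vertices, so the sum over $T_i$ contributes a factor $O(d_1(\theta))$. In the two special cases, some $T_i$ contains two known vertices and contributes only $O(d_2(\theta))$. Indeed, we can take the first set containing $v'$, or a set which meets the union of its predecessors in two or more vertices.
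\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:thin}]
For $2\le|S|\le r$, let
\[
\kappa(S):=\sum_{\cT}\prod_{T\in\cT}(\eul^{\theta_0(T)}-1),
\]
where $\cT$ runs over the connected families with union $S$. By Proposition~\ref{prop:connected}, $\kappa$ is tame, and $\kappa(\{u,v\})=M_{uv}$. Expand $\Phi(R)=\prod_{T\In R}(1+(\eul^{\theta_0(T)}-1))$ and split each family into its components. This shows that $\Phi(R)$ is the sum of $\prod_i\kappa(S_i)$ over all collections $\{S_i\}$ of disjoint subsets of $R$ of size at least two. Hence
\begin{equation}\label{eq:moments}
\E\prod_{v\in R}(1+\zeta_v)=\Phi(R)
\end{equation}
for every centred random vector $\zeta\in\mathbb R^X$ whose cumulants of orders $2,\dots,r$ are given by $\kappa$. We construct such a vector as a sum of $r$ independent centred vectors. Let $\eta:=N^{-\gamma}$.

\medskip
\emph{Step 1: Pairs.} The matrix $\eta^2\,\mathrm{Id}+M$ is positive definite. The first summand is a Gaussian vector with this covariance matrix. Its cumulants agree with $\kappa$ on pairs and vanish on larger sets. Wvhp all its coordinates are at most $\eta\log N$ in absolute value.

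\medskip
\emph{Step 2: Sets of size $j\ge3$.} Suppose that $\theta$ is tame and supported on $j$-sets. Order $X$, let $(g_v)_{v\in X}$ be independent uniform signs, write $g_W:=\prod_{v\in W}g_v$, and consider the vector
\begin{equation}\label{eq:chaos}
\zeta'_v:=\eta g_v+\eta^{1-j}\sum_{T:\,\max T=v}\theta(T)g_{T-v}.
\end{equation}
The second term has variance at most $\eta^{2-2j}d_1(\theta)d_2(\theta)\lesssim p$. So by hypercontractivity with $\ell=\log N$, wvhp $|\zeta'_v|\le2\eta$ for all $v$. We claim that the cumulant function of $\zeta'$ is the sum of $\theta$, a negligible function, and a tame function supported on sets of size greater than $j$.

To see this, expand the cumulant of a set $S$ by multilinearity. A term selects for each $v\in S$ a monomial $g_{W_v}$, where either $W_v=\{v\}$, or $W_v=T_v-v$ for some $T_v$ with $\max T_v=v$. Let $\cT$ be the family of the selected sets $T_v$, which are distinct. The cumulant of the monomials is $O(1)$. It vanishes unless the sets $W_v$ form a connected family. It also vanishes if some vertex lies in exactly one $W_v$, as one sees by changing the sign of that vertex. So in a non-zero term, $\cT$ is non-empty and connected, and $S\In\bigcup\cT$. Each $\cT$ thus occurs in $O(1)$ non-zero terms, and these are $\lesssim$ its weight in absolute value.

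If $\cT=\{T\}$, then $S=T$. The product of all the monomials is then $1$, and each non-empty proper subproduct has mean zero, so the term equals $\theta(T)$. By Proposition~\ref{prop:connected}, the families which are not trees contribute a negligible function, and the trees with at least two members contribute a tame function. Such a tree has at least $2(j-1)>j$ vertices $z$ which lie in only one member $T_v$. Each of them belongs to $S$: either $z=v$, or $z\in W_v$ and the second selected set containing $z$ must be $W_z=\{z\}$. This proves the claim.

For $j=3,\dots,r$ in turn, we add an independent vector of the form \eqref{eq:chaos}. Before round $j$, the difference between $\kappa$ and the cumulant function obtained so far is a negligible function plus a tame function on sets of size at least $j$. We take $\theta$ to be the restriction of the tame function to $j$-sets. By the claim, the same description then holds for $j+1$. So after round $r$ the difference is a negligible function $\nu$.

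\medskip
\emph{Step 3: The negligible remainder.} Activate each set $T$ independently with probability $|\nu(T)|\eta^{-|T|}$. For an active set $T$, choose signs $(g^T_v)_{v\in T}$ uniformly subject to their product being the sign of $\nu(T)$, and add $\eta g_v^T$ to coordinate $v$. The contribution of $T$ has moment $\nu(T)$ on $T$ and moment zero on every other non-empty set. The same is therefore true of its cumulants. The expected number of active sets at any vertex is at most $\eta^{-r}d_1(\nu)\le1$. So wvhp this last summand has all coordinates at most $\eta\log^2N$ in absolute value.

\medskip
The sum $\zeta$ of all these vectors satisfies \eqref{eq:moments}, and wvhp $|\zeta_v|\le1/2$ for all $v$. In that case we put each $v$ into $I$ independently with probability $(1+\zeta_v)/2$, and otherwise we let $I:=\emptyset$. Since $\E\zeta_v^{2r}\le N^{O(1)}$, the Cauchy--Schwarz inequality shows that the exceptional event contributes $N^{-\omega(1)}$ to \eqref{eq:moments}. The bound on $|I|$ follows from Chernoff's bound.
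\end{proof}

\section{Independent sets in uncrowded hypergraphs}\label{sec:uncrowded}

The following lemma is the source of the logarithmic factor.

\begin{lemma}[Independent set lemma]\label{lem:uncrowded}
Let $H$ be an uncrowded $r$-graph on $N$ vertices in which every vertex has degree at most $N^\beta$. There is a random independent set $I$ of $H$ such that wvhp $|I|\ge pN/10$, and such that
\[
\pr(R\In I)=(p/2)^{|R|}\pm N^{-\omega(1)}
\]
for every independent set $R$ with $|R|\le r$.
\end{lemma}

\begin{proof}
Let $V(H)=[N]$. We choose $x_v\in\{0,1\}$ and $y_v\in[-1,1]$ for $v=1,\dots,N$ in turn, writing $y_S:=\prod_{u\in S}y_u$. At step $v$, put
\[
w_v:=p\prod_{e\in H:\,\max e=v}(1-y_{e-v}),\qquad \pi_v:=w_v\one_{w_v\le\bar p},\qquad \rho_v:=\frac{\pi_v}{1-\pi_v}.
\]
With probability $\pi_v$ let $x_v:=1$ and $y_v:=1$. Otherwise let $x_v:=0$ and $y_v:=-\rho_v$. Conditionally on the earlier steps,
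\begin{equation}\label{eq:y}
\E y_v=0,\qquad\E|y_v|=2\pi_v,\qquad\E y_v^2=\rho_v\le2\bar p.
\end{equation}
The set $X:=\{v:x_v=1\}$ is independent, since $w_v=0$ if $\max e=v$ and $e-v\In X$. Let $w_v^t$ be defined like $w_v$, but using only the edges with $e-v\In[t]$.

All these quantities are functions of $x\in\{0,1\}^N$. For $|R|\le r$, let $\E_R$ denote expectation for the modified process in which we always set $x_v=y_v=1$ when $v\in R$. For any function $\Psi$ of $x$, we have
\begin{equation}\label{eq:change}
\E[\one_{R\In X}\Psi]=\E_R\Big[\Psi\prod_{v\in R}\pi_v\Big].
\end{equation}

We first show that the cut-off at $\bar p$ hardly matters. Let $\sigma_v$ be the sum of $|y_{e-v}|$ over the edges with $\max e=v$ and $e-v\not\In X$, and let $\sigma:=\max_v\sigma_v$. Then $w_v^t\le p\eul^\sigma$ for all $v$ and $t$. So all these weights are at most $\bar p$ unless the event $\mathcal B:=\{\sigma>\gamma\log N\}$ occurs.

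\begin{claim}\label{cl:cutoff}
$\E_R[\eul^{r\sigma}\one_{\mathcal B}]=N^{-\omega(1)}$ whenever $|R|\le r$.
\end{claim}

\noindent\emph{Proof of claim.}
Fix $v$ and a set $W\In\bigcup_{\max e=v}(e-v)$. Since $H$ is uncrowded, the sets $e-u$ with $\max e=u\in W$ are disjoint from each other and from $W$. Consider the non-negative process
\[
S_t:=\prod_{u\in W\sm R,\ u\le t}|y_u|\prod_{u\in W\sm R,\ u>t}2w_u^t.
\]
At step $t$ at most one factor changes. If $t\in W\sm R$, then $2w_t$ is replaced by $|y_t|$, whose conditional mean is $2\pi_t\le2w_t$. Otherwise $S_{t-1}$ is multiplied by at most one term $1-y_{e-u}$, where $\max(e-u)=t$. This term has conditional mean $1$ if $t\notin R$, and it is always at most $2$. Hence
\[
\E_R|y_W|\le2^r(2p)^{|W\sm R|}\le p^{-r}(2p)^{|W|}.
\]
Let $\lambda:=1/(2\bar p)$. Each summand of $\sigma_v$ is at most $1/\lambda$, and $\eul^z\le1+2z$ on $[0,1]$. The sets $e-v$ are disjoint, so expanding the product below and using \eqref{eq:p} gives
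\[
\E_R\,\eul^{\lambda\sigma_v}\le\E_R\prod_{\max e=v}(1+2\lambda|y_{e-v}|)\le p^{-r}\exp\big(2\lambda(2p)^{r-1}N^\beta\big)=p^{-r}N^{\lambda\gamma/2}.
\]
Thus $\E_R[\eul^{r\sigma}\one_{\mathcal B}]\le N^{-(\lambda-r)\gamma}\cdot Np^{-r}N^{\lambda\gamma/2}$. As $\lambda\to\infty$, the claim follows.

\begin{claim}\label{cl:sums}
Wvhp $|X|\ge pN/2$, and for all $v$ and all $0\le j\le r-1$,
\begin{equation}\label{eq:sums}
\sum_{e\ni v}\ \sum_{S\in\binom{e-v}{j}}|y_S|\lesssim p^{j-r+1}.
\end{equation}
\end{claim}

\noindent\emph{Proof of claim.}
The sum $\sum_vw_v^t$ is a martingale in $t$ which starts at $pN$. Stop it once some $w_v^t$ exceeds $\bar p$. Its increments are then at most $N^\beta\bar p$ in absolute value. By Azuma's inequality and Claim~\ref{cl:cutoff} with $R=\emptyset$, wvhp $\sum_v\pi_v=\sum_vw_v=(1\pm o(1))pN$. Applying Azuma's inequality to $\sum_v(x_v-\pi_v)$ gives the bound on $|X|$.

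Split the sum in \eqref{eq:sums} into at most $2^r$ sums $\Sigma$, each of which uses one set $S$ from each edge. The sets within one sum are disjoint, and $\E|y_W|\le(2\bar p)^{|W|}$ for every $W$ by \eqref{eq:y}. So $\E\,\eul^\Sigma\le\exp(2(2\bar p)^jN^\beta)$. Hence wvhp $\Sigma\le2(2\bar p)^jN^\beta+\log^2N\lesssim p^{j-r+1}$, which proves the claim.

\medskip
We now define the correction factors. For $u\in e$, the \emph{tail of $e$ at $u$} is $e\sm[u]$, and we let $b_{e,u}:=y_{e\cap[u-1]}$. For a set $\cE$ of at most $r$ edges through $u$, put
\[
\phi_u(\cE):=\pi_u\prod_{e\in\cE}(1-b_{e,u})+(1-\pi_u)\prod_{e\in\cE}(1+\rho_ub_{e,u}).
\]
This is the conditional mean of $\prod_{e\in\cE}(1-b_{e,u}y_u)$ at an unmodified step $u$. View it as a multilinear polynomial in the $b_{e,u}$. By \eqref{eq:y}, its constant term is $1$, it has no linear terms, its quadratic coefficients equal $\rho_u$, and its higher coefficients are at most $\rho_u$ in absolute value.

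For $|R|\le r$, let $\cE_u(R)$ be the set of edges through $u$ whose tail at $u$ is a non-empty subset of $R$. These tails are disjoint, so $|\cE_u(R)|\le r$. Define
\[
\Phi(R):=\prod_{u\notin R}\phi_u(\cE_u(R))^{-1}.
\]
A factor differs from $1$ only if $|\cE_u(R)|\ge2$. As $H$ is uncrowded, this happens for at most $\binom r2$ vertices $u$. So we always have $0<\Phi(R)\le2$.

\begin{claim}\label{cl:identity}
$\E[\one_{R\In X}\Phi(R)]=p^{|R|}\pm N^{-\omega(1)}$ for every independent set $R$ with $|R|\le r$.
\end{claim}

\noindent\emph{Proof of claim.}
Since $R$ is independent, an edge $e$ with $\max e\in R$ belongs to $\cE_u(R)$ for exactly one $u\notin R$, namely $u=\max(e\sm R)$. No other edge belongs to any $\cE_u(R)$. If $y=1$ on $R$, we therefore have
\[
\Phi(R)\prod_{v\in R}w_v=p^{|R|}\prod_{u\notin R}\frac{\prod_{e\in\cE_u(R)}(1-b_{e,u}y_u)}{\phi_u(\cE_u(R))}.
\]
The factor of $u$ is determined at step $u$ and has conditional mean $1$. So the $\E_R$-expectation of the left side is exactly $p^{|R|}$. Replacing each $w_v$ by $\pi_v$ changes it by at most $2\E_R[\eul^{r\sigma}\one_{\mathcal B}]$. Now use \eqref{eq:change} and Claim~\ref{cl:cutoff}.

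\medskip
The last two claims verify the hypotheses of the Thinning lemma.

\begin{claim}\label{cl:tame}
If \eqref{eq:sums} holds, then there is a tame function $\theta_0$ such that $\log\Phi(R)=\sum_{T\In R}\theta_0(T)$ for all $R\In X$ with $|R|\le r$.
\end{claim}

\noindent\emph{Proof of claim.}
Define $\alpha_u$ by M\"obius inversion from $-\log\phi_u(\cE)=\sum_{\cE'\In\cE}\alpha_u(\cE')$. Then $\alpha_u(\cE)=0$ if $|\cE|\le1$. Omitting an edge $e$ amounts to setting $b_{e,u}=0$. So $\alpha_u(\cE)$ is the integral of the mixed partial derivative of $-\log\phi_u$ as each variable runs from $0$ to $b_{e,u}$. This derivative is $O(\bar p)$, and hence
\[
|\alpha_u(\cE)|\le O(\bar p)\prod_{e\in\cE}|b_{e,u}|.
\]
Consider the pairs $(u,\cE)$ for which $|\cE|\ge2$, all tails at $u$ are non-empty, and their union $T$ is a subset of $X$ of size at most $r$. Each such pair contributes $\alpha_u(\cE)$ to $\theta_0(T)$. If $u\in X$ and $|T|<r$, it also contributes $-\alpha_u(\cE)$ to $\theta_0(T\cup\{u\})$. The second contribution accounts for the restriction $u\notin R$ in the definition of $\Phi$, so the required identity holds.

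For these pairs we have $b_{e,u}=y_{e-u}$. Use \eqref{eq:sums} with $j=r-1$. In absolute value, the pairs with a given $u$ and a given edge $e\in\cE$ contribute $\lesssim p|y_{e-u}|$ in total, and the pairs with a given $u$ contribute $\lesssim p$. If $T\cup\{u\}$ contains two given vertices, then $u$ lies in an edge containing both, or is joined to them by two different edges. This leaves at most $r+1$ choices for $u$, so $d_2(\theta_0)\lesssim p$. Finally, \eqref{eq:sums} with $j=r-2$ gives
\[
d_1(\theta_0)\lesssim p+p\max_v\sum_{e\ni v}\sum_{u\in e-v}|y_{e-u-v}|\lesssim1.
\]

\begin{claim}\label{cl:norm}
Wvhp the matrix $M$ defined from $\Phi$ and $X$ as in Lemma~\ref{lem:thin} satisfies $\|M\|\lesssim p^{1/2}$.
\end{claim}

\noindent\emph{Proof of claim.}
All estimates below hold wvhp. Define an $N\times N$ matrix $A$ by $A_{uv}:=y_{e-u-v}$ if $u<v$ are the last two vertices of an edge $e$, and $A_{uv}:=0$ otherwise. Since $r\ge3$, we can write $A=\sum_zy_zB_z$. Here $B_z$ has the entry $y_{e\cap[z-1]}$ in position $(u,v)$ for each edge $e$ whose last three vertices are $z<u<v$. The matrix $B_z$ is determined before step $z$ and has at most one non-zero entry in each row and column. So $\|B_z\|\le1$, and the matrices $\sum B_zB_z^\top$ and $\sum B_z^\top B_z$ are diagonal. Their entries are $\lesssim p^{-2}$ by \eqref{eq:sums} with $j=r-3$. Lemma~\ref{lem:freedman} now gives
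\[
\|A\|\lesssim p^{-1/2}.
\]

Let $C$ be obtained from $A^\top\diag(\rho)A$ by setting the diagonal to zero. Then $\|C\|\lesssim1$. For $v\ne v'$, the sum $C_{vv'}=\sum_u\rho_uA_{uv}A_{uv'}$ has at most one non-zero term. So $|C_{vv'}|\le2\bar p$ and $\Phi(\{v,v'\})=1/(1+C_{vv'})$. Moreover, \eqref{eq:sums} with $j=r-1$ and $j=r-2$ shows that for all $v\in[N]$,
\begin{equation}\label{eq:rows}
\sum_{v'\in X}C_{vv'}^2\le(2\bar p)^2\sum_u|A_{uv}|\sum_{v'\in X}|A_{uv'}|\lesssim p.
\end{equation}
Let $Q:=\diag(x)$, and extend $M$ by zeros to an $N\times N$ matrix. The symmetric matrix $M+QCQ$ has entries $x_vx_{v'}C_{vv'}^2/(1+C_{vv'})$, so its norm is $\lesssim p$ by \eqref{eq:rows}. It remains to bound $\|QCQ\|$.

Write $C=L+L^\top$, where $L$ is strictly lower triangular. By repeatedly halving $[N]$, we can express $L$ as a sum of $\lceil\log_2N\rceil$ matrices, each consisting of submatrices of $C$ on disjoint rows and disjoint columns. So $\|L\|\lesssim1$. Let $B'_v$ be the matrix obtained from $LQ$ by keeping only row $v$. It is determined before step $v$, and
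\[
QLQ=\diag(\pi)LQ+\sum_v(x_v-\pi_v)B'_v.
\]
The first term has norm at most $\bar p\|L\|\lesssim p$. For the second term, \eqref{eq:rows} gives $\|\sum_vB'_vB_v'^\top\|=\max_v\|B'_v\|^2\lesssim p$, while $\|\sum_vB_v'^\top B'_v\|=\|LQ\|^2\lesssim1$. By Lemma~\ref{lem:freedman} its norm is $\lesssim p^{1/2}$. This proves the claim.

\medskip
If the conclusions of Claims~\ref{cl:sums} and~\ref{cl:norm} hold, we obtain $I$ by applying Lemma~\ref{lem:thin} to $X$ and the function from Claim~\ref{cl:tame}. Otherwise we let $I:=\emptyset$. Then $I$ is independent, and wvhp $|I|\ge pN/10$. Since $\Phi\le2$, we have $\pr(R\In I)=2^{-|R|}\E[\one_{R\In X}\Phi(R)]\pm N^{-\omega(1)}$. Claim~\ref{cl:identity} completes the proof.
\end{proof}

\section{Random samples}\label{sec:sample}

Call an $r$-graph \emph{$D$-good} if all pairs have degree at most $D$, all vertices have degree at most $N^\beta$, and it is the union of an uncrowded $r$-graph and $D$ star forests. We allow star forests, rather than just matchings, because two sampled vertices may well have the same link.

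\begin{lemma}[Sampling lemma]\label{lem:sample}
There exists $D=D(r)$ such that the following holds for $1/n\ll1/N\ll1/r$. Let $H$ be an $r$-graph on $n$ vertices with $\Delta(H)\le\delta n$, where $\delta:=N^{\beta-r+1}/D$. Let $P$ be a set of at most $\ell:=r(2^r+1)$ vertices. Let $U\supseteq P$ be a random vertex set such that $\pr(W\In U)\le(2N/n)^{|W|}$ whenever $W\cap P=\emptyset$. Then $H[U]$ is $D$-good with probability at least $1-N^{-3r}$.
\end{lemma}

\begin{proof}
We choose constants $D_1,D_2,D_3,D$ in this order, each depending only on $r$. In a sequence of distinct vertices, call a vertex \emph{tied} if it forms an edge of $H$ with $r-1$ earlier ones. Let $t_0:=\ell+4r$.

\medskip
\emph{Step 1: Few tied vertices.} We claim that with probability at least $1-N^{-4r}$,
\begin{equation}\label{eq:tied}
\text{each sequence of $w\le N^{1/(4r)}$ vertices of $U$ has at most $\frac{w}{r-3/2}+t_0$ tied vertices.}
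\end{equation}
There are at most $(w+1)^\ell2^w$ ways to place vertices of $P$ and to specify the tied positions. Each tied position can be filled in at most $w^{r-1}\delta n\le N^{-(r-5/4)}n$ ways. So the expected number of sequences of length $w$ which violate \eqref{eq:tied} is at most
\[
(w+1)^\ell(4N)^wN^{-(r-5/4)(w/(r-3/2)+4r)}\le(w+1)^\ell4^wN^{-w/(4r)-4r}.
\]
Summing over $w$ proves the claim. In Steps 2 and 3 we assume \eqref{eq:tied}.

\medskip
\emph{Step 2: Small sets are sparse.} Let $A\In U$ with $2\le|A|\le N^{1/(8r)}$, and list its vertices. While some edge of $H[U]$ with at least two vertices in $A$ is not completely listed, append its missing vertices. Each round adds at most $r-2$ vertices, the last of which is tied. By \eqref{eq:tied} there are at most $2|A|+2rt_0$ rounds. So all edges with at least two vertices in $A$ lie within a set of size $O(|A|)$. In particular, all pairs have degree at most $D_1$ in $H[U]$.

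Next, each $W\In U$ with $|W|\le N^{1/(4r)}$ spans at most $D_2|W|$ edges. If not, pass to a subset $W'$ in which all vertex degrees exceed $D_2$. Every vertex of $W'$ lies in $m\ge D_2/(rD_1)$ edges of $H[W']$ which are otherwise disjoint. In a random ordering of $W'$, it fails to be tied with probability at most $\int_0^1(1-z^{r-1})^m\,dz\le1/10$, provided $D_2$ is large. So some ordering has at least $9|W'|/10$ tied vertices. As $r\ge3$ and $|W'|\ge m$ is large, this contradicts \eqref{eq:tied}.

Combining these two facts, $O(|A|)$ edges of $H[U]$ have two or more vertices in $A$.

\medskip
\emph{Step 3: Star forests.} Let $J\In H[U]$ be non-empty and cover at most $N^{1/(8r)}$ vertices. At most $r|J|/D_3$ vertices have degree greater than $D_3$ in $J$. So by Step~2, if $D_3$ is large, some edge of $J$ contains at most one of them. Removing such edges repeatedly, we can order $J$ as $e_1,e_2,\dots$ so that $e_i$ has $r-1$ vertices of degree at most $D_3$ in $\{e_1,\dots,e_i\}$. Call these vertices the \emph{body} of $e_i$. Each vertex lies in at most $D_3$ bodies, as one sees from the last of them.

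Say that two edges \emph{conflict} if one meets the body of the other. At most $(r-1)D_3$ earlier edges meet the body of $e_i$, and at most $D_3$ bodies contain the remaining vertex of $e_i$. So we can greedily colour $J$ with $rD_3+1\le D$ colours such that conflicting edges have different colours. Each colour class is a star forest.

\medskip
\emph{Step 4: Vertex degrees and short cycles.} If all pairs have degree at most $D_1$, then a vertex $v$ of degree greater than $N^\beta$ lies in $m:=\lceil N^\beta/(2rD_1)\rceil$ edges which, apart from $v$, are disjoint from each other and from $P$. The expected number of such configurations in $U$ is at most $(2N+\ell)(\delta(2N)^{r-1})^m/m!$. For large $D$ this is $N^{-\omega(1)}$.

As long as $H[U]$ has a cycle of length at most four, take a shortest cycle and delete all vertices of its edges. Let $Z$ be the set of deleted vertices. A shortest cycle of length $t$ covers at most $(r-1)t$ vertices, and each of its edges has a vertex in none of its other edges. (For $t\ge3$ this uses minimality and $r\ge3$.) So its vertex set has an ordering with at least $t$ tied vertices. The sum of $(2N/n)^{|W|}$ over all vertex sets $W$ of this kind in $H$ is therefore $O(\sum_{t\le4}(N^{r-1}\delta)^t)=O(N^{4\beta})$. Hence the probability that $U\sm P$ contains $m'$ disjoint such sets is at most $O(N^{4\beta})^{m'}/m'!$. Taking $m':=\lceil N^{5\beta}\rceil$, we find that wvhp $|Z|=O(N^{5\beta})$.

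If none of the exceptional events occurs, the edges meeting $Z$ cover at most $rN^\beta|Z|\le N^{1/(8r)}$ vertices. By Step~3 they split into $D$ star forests. The other edges form an uncrowded $r$-graph.
\end{proof}

\section{Proof of the main theorems}\label{sec:proofs}

\subsection{Main complex theorem}

\begin{proof}[Proof of Theorem~\ref{thm:super}]
Let $D$ be as in Lemma~\ref{lem:sample}, let $a:=(1+r^22^r)D$, and let $N_0$ be large in terms of $r$. Choose the least $N\ge\max\{f,N_0\}$ such that $5^{-a}pN\ge40f$. By minimality, $pN=O_r(f)$. So by \eqref{eq:p} there is $c=c(r)>0$ such that
\[
\frac{N^{\beta-r+1}}{D}=\frac{\gamma\log N}{2^{r+1}D(pN)^{r-1}}\ge c\,\frac{\log f}{f^{r-1}}.
\]
If $G$ satisfies \eqref{eq:degree}, then Lemma~\ref{lem:sample} applies to its complement $H$.

Fix $0\le i\le s$ and $B\In G^{\leftrightarrow(i)}$ with $1\le|B|\le2^i$. Put $K:=(G^\leftrightarrow)_B$, $m:=f-i$ and $k:=s-i$. We have to show that $K$ is an $(\eps,\xi,m,k)$-complex. In estimates involving $n$, the implicit constants may depend on $f$ and $r$, but not on $\eps$ or $\xi$.

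\medskip
\emph{Step 1: A random member of $K$.} Let $U$ be a uniformly random $N$-subset of $V(K)$, and let $U^+:=U\cup\bigcup B$. If $H[U^+]$ is not $D$-good, let $I:=\emptyset$. Otherwise, consider the hypergraph
\[
L:=\{h\sm b:\ b\in B,\ h\in H[U\cup b],\ h\cap b\ne\emptyset\}.
\]
A subset of $U$ belongs to $K$ if and only if it is independent in $H[U]\cup L$. We have $\emptyset\notin L$, since $B\In G^\leftrightarrow$. As pairs have degree at most $D$ in $H[U^+]$, each vertex lies in at most $r2^rD$ edges of $L$. An edge of $L$ of size one arises from an edge $h$ with $r-1\ge2$ vertices in $\bigcup B$, so there are at most $(r2^r)^2D$ of these. The other edges of $L$ split into $r^22^rD$ matchings.

So apart from its edges of size one, $H[U]\cup L$ is the union of an uncrowded $r$-graph and $a$ (possibly empty) star forests and matchings, all regarded as hypergraphs on $U$. Apply Lemma~\ref{lem:uncrowded} to the former and Lemma~\ref{lem:parity} to each of the latter, independently. Obtain $I$ by intersecting the resulting sets and deleting the vertices which form edges of size one. Then $I\in K$, and wvhp $|I|\ge5^{-a}pN/20\ge2f$. If $|I|<2f$, we replace $I$ by $\emptyset$.

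Let $e\in K^{(k)}$. Given any $U\supseteq e$ for which $H[U^+]$ is $D$-good, the probability that $e\In I$ and $|I|\ge2f$ is $(2^{-a-1}p)^k\pm N^{-\omega(1)}$. Now condition on $e\In U$, and apply Lemma~\ref{lem:sample} to $U^+$ with $P:=e\cup\bigcup B$. This gives
\begin{equation}\label{eq:uniform}
\pr(e\In I,\ |I|\ge2f)=(1\pm2N^{-3r})\lambda,\quad\text{where }\lambda:=(2^{-a-1}p)^k\,\pr(e\In U)=\Theta(n^{-k}).
\end{equation}
Note that $\lambda$ does not depend on $e$. Also, $\pr(J\In I)=O(n^{-|J|})$ for all $J$ with $|J|\le2f$. A union bound therefore shows that
\begin{equation}\label{eq:many}
\text{each $e\in K^{(k)}$ lies in $\Omega(n^{j-k})$ members of $K^{(j)}$, for all $k\le j\le2f$.}
\end{equation}
This settles the case $k=0$, so let $k\ge1$.

\medskip
\emph{Step 2: Conditions \ref{C1} and \ref{C2}.} We have $2N^{-3r}\le\tau:=(2f)^{-2r}/4$. So by \eqref{eq:uniform} and Lemma~\ref{lem:correct}, there is a function $\psi$ on $K^{(m)}$ whose values are all $\Theta(n^{k-m})$, such that $\sum_{Z\supseteq e}\psi(Z)=1$ for all $e\in K^{(k)}$. Put each $Z\in K^{(m)}$ into $Y$ independently with probability $\psi(Z)/\max\psi$. The expected number of members of $Y$ containing $e$ is $1/\max\psi=\Theta(n^{m-k})$ for every $e$. By Chernoff's bound, \ref{C1} holds with probability $1-o(1)$ as $n\to\infty$.

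Each $Z$ is chosen with probability $\Omega(1)$. So by \eqref{eq:many}, the number of sets counted in \ref{C2} for a given $e$ has mean $\Omega(n^m)$. There are $O(n^{m-j})$ sets $Z$ with $|Z\cap e|=j$, and each of them affects this number by at most $n^j$. The squares of these bounds sum to $O(n^{m+k})$. By McDiarmid's inequality, the number is at least half its mean with probability $1-\eul^{-\Omega(n)}$. Thus some choice of $Y$ satisfies both conditions.

\medskip
\emph{Step 3: Condition \ref{C3}.} If $s<r$, then $K^{(k)}$ is complete and there is nothing to prove. Let $s=r$, and let $e$ be any $k$-subset of $V(K)$. Adding the edges $e\cup b$ with $b\in B$ to $G$ preserves \eqref{eq:degree} and turns $K^{(k)}$ into $K^{(k)}\cup\{e\}$. So \ref{C3} follows from \eqref{eq:many} for the enlarged $r$-graph, with $j=m$.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:main} and~\ref{thm:factor}]
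By Theorem~\ref{thm:super}, we can apply Theorem~\ref{thm:GKLO} to $G^\leftrightarrow$. For Theorem~\ref{thm:main} take $s=r$. For Theorem~\ref{thm:factor} take $F=K_f^{(s)}$, and note that $G^{\leftrightarrow(s)}=K_n^{(s)}$.
\end{proof}

\subsection{Proofs of Corollaries~\ref{cor:threshold} and~\ref{cor:arbitrary}}
Both use the following consequence of \cite[Lemma~9.4]{GKLO}.

\begin{lemma}\label{lem:divisible}
Let $F^*$ be an $r$-graph on $f^*>r$ vertices with an $F$-decomposition whose members pairwise share fewer than $r$ vertices. Let $n$ be large, and let $G$ be an $r$-graph on $n$ vertices with $\delta(G)\ge(1-(f^*)^{1-r}/2)n$. Then there is an $F$-divisible $T\In G$, with $\Delta(T)$ bounded in terms of $f^*$, which has the following property. For each $F$-divisible $r$-graph $G'$ on $V(G)$ which is edge-disjoint from $T$, there is $T'\In T$ such that $G'\cup T'$ is $F^*$-divisible and $T\sm T'$ has an $F$-decomposition.
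\end{lemma}

\begin{proof}[Proof of Corollary~\ref{cor:threshold}]
The upper bound is Theorem~\ref{thm:main}. For the lower bound we may assume that $b_r\log f<f^{r-1}$. Let $G$ be a large $K_f^{(r)}$-free $r$-graph satisfying \eqref{eq:lower}. Apply Lemma~\ref{lem:divisible} to the complete $r$-graph on $V(G)$, with a single edge as $F$ and with $F^*=K_f^{(r)}$. This gives a $K_f^{(r)}$-divisible $r$-graph $(G\sm T)\cup T'$ of minimum degree at least $\delta(G)-O(1)$. It has $\Omega(n^r)$ edges, but each copy of $K_f^{(r)}$ in it uses one of the $O(n^{r-1})$ edges of $T$. So it has no decomposition.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:arbitrary}]
We follow \cite[Lemma~9.2]{GKLO}, but use fewer permutations. Let $V(F)=[f]$. By a theorem of Kuperberg, Lovett and Peled~\cite{KLP}, there is a set $\Pi$ of $f^{O(r)}$ permutations of $[f]$ such that a random member of $\Pi$ maps each $(r-1)$-tuple of distinct elements to a uniformly random such tuple. Choose a prime $q$ between $\max\{f,|\Pi|\}$ and twice this number, and assign distinct elements $a_\pi\in\mathbb F_q$ to the permutations $\pi\in\Pi$.

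For each $\pi\in\Pi$ and each polynomial $h$ over $\mathbb F_q$ of degree at most $r-1$ whose coefficient of degree $r-1$ is $a_\pi$, embed $F$ into $[f]\times\mathbb F_q$ by $v\mapsto(\pi(v),h(\pi(v)))$. These copies pairwise share fewer than $r$ vertices. Let $F^*$ be their union. An $(r-1)$-set with distinct first coordinates lies in the vertex set of exactly one copy for each $\pi$. So all such sets have the same degree, by the choice of $\Pi$. Sets with a repeated first coordinate have degree zero. By double counting, $F^*$ is weakly regular.

Let $G$ be large and $F$-divisible, with $\delta(G)\ge(1-c'(fq)^{1-r})n$ for a small constant $c'=c'(r)$. By Lemma~\ref{lem:divisible} with $G':=G\sm T$, we can make $G$ $F^*$-divisible by removing an $F$-decomposable subgraph of bounded maximum degree. By Theorem~\ref{thm:main}, the rest has an $F^*$-decomposition, and hence an $F$-decomposition. As $(fq)^{r-1}=f^{O(r^2)}$, the result follows.
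\end{proof}

\subsection{Proof of Theorem~\ref{thm:graphs}}
For graphs, a suitable random independent set is given by the measure which Shearer~\cite{Sh} introduced in his work on the local lemma. Fix $\eps\in(0,1)$, let $1/n\ll1/f\ll\eps$, and let $G$ be a graph on $n$ vertices with $\delta(G)\ge(1-(1-\eps)/(\eul f))n$. Its complement $H$ has maximum degree at most $d:=\lfloor(1-\eps)n/(\eul f)\rfloor-1$. Let $q:=1/(\eul(d+1))$ and $V:=V(G)$. Let $\Gamma(S)$ consist of $S$ and all its neighbours in $H$. For $W\In V$, put
\[
Z_W(z):=\sum_{S\In W\text{ independent in }H}(-z)^{|S|}.
\]
We have $Z_W=Z_{W-v}-zZ_{W\sm\Gamma(v)}$ for $v\in W$. Since $(1+1/d)^d\le\eul$, induction on $|W|$ shows that for $0\le z\le q$ all these numbers are positive and
\[
\frac d{d+1}\le\frac{Z_W(z)}{Z_{W-v}(z)}\le1-z.
\]
By M\"obius inversion, the formula $\pr(I=S):=q^{|S|}Z_{V\sm\Gamma(S)}(q)$ therefore defines a random independent set $I$ of $H$ with $\pr(S\In I)=q^{|S|}$ for all independent $S$. For $e\in G$, we obtain
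\[
\E\big[(1-\eps)^{|I|-2}\bigm|e\In I\big]=Z_{V\sm\Gamma(e)}(\eps q)\le\eul^{-\eps q(n-2d-2)}\le\eul^{1-\eps f/(1-\eps)}.
\]
As $\eps/(1-\eps)>-\log(1-\eps)$, Markov's inequality gives $\pr(|I|<f+2\mid e\In I)\le\eul^{-\Omega_\eps(f)}$. Apply Lemma~\ref{lem:correct} to $G^\leftrightarrow$ with $k=2$, $m=f$ and $\lambda=q^2$. This yields non-negative weights on the copies of $K_f$ which sum to one on each edge, that is, a fractional $K_f$-decomposition of $G$. By~\cite{GKLMO}, the minimum degree thresholds for fractional $K_f$-decompositions and for $K_f$-decompositions coincide. The theorem follows.\qed

\begin{thebibliography}{99}

\bibitem{AKPSS} M.~Ajtai, J.~Koml\'os, J.~Pintz, J.~Spencer and E.~Szemer\'edi, Extremal uncrowded hypergraphs, \emph{J. Combin. Theory Ser. A} 32 (1982).

\bibitem{BKLMO} B.~Barber, D.~K\"uhn, A.~Lo, R.~Montgomery and D.~Osthus, Fractional clique decompositions of dense graphs and hypergraphs, \emph{J. Combin. Theory Ser. B} 127 (2017).

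\bibitem{DHLP} M.~Delcourt, C.~Henderson, T.~Lesgourgues and L.~Postle, Hypergraph Hajnal--Szemer\'edi, arXiv:2611.26513.

\bibitem{DLP} M.~Delcourt, T.~Lesgourgues and L.~Postle, Fractional clique decompositions of dense hypergraphs, arXiv:2510.07225.

\bibitem{DP} M.~Delcourt and L.~Postle, A proof of Nash-Williams' conjecture, arXiv:2606.11178.

\bibitem{Dh} A.~Dhawan, Fractional coloring via entropy, arXiv:2603.17730.

\bibitem{DLMVY} A.~Dhawan, L.~Li, A.~Methuku, M.-Q.~Vo and K.~Yuan, Random independent sets in uncrowded hypergraphs, arXiv:2610.08707.

\bibitem{GKLMO} S.~Glock, D.~K\"uhn, A.~Lo, R.~Montgomery and D.~Osthus, On the decomposition threshold of a given graph, \emph{J. Combin. Theory Ser. B} 139 (2019).

\bibitem{GKLO} S.~Glock, D.~K\"uhn, A.~Lo and D.~Osthus, The existence of designs via iterative absorption: hypergraph $F$-designs for arbitrary $F$, \emph{Mem. Amer. Math. Soc.} 284 (2023); arXiv:1611.06827.

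\bibitem{GKO} S.~Glock, D.~K\"uhn and D.~Osthus, Extremal aspects of graph and hypergraph decomposition problems, in \emph{Surveys in Combinatorics 2021}, Cambridge University Press, 2021.

\bibitem{HP} C.~Henderson and L.~Postle, On the hypergraph Nash-Williams' conjecture, arXiv:2512.04071.

\bibitem{Ke} P.~Keevash, The existence of designs, arXiv:1401.3665.

\bibitem{KMV} A.~Kostochka, D.~Mubayi and J.~Verstra\"ete, On independent sets in hypergraphs, \emph{Random Structures Algorithms} 44 (2014).

\bibitem{KLP} G.~Kuperberg, S.~Lovett and R.~Peled, Probabilistic existence of regular combinatorial structures, \emph{Geom. Funct. Anal.} 27 (2017).

\bibitem{LM} A.~Lo and K.~Markstr\"om, $F$-factors in hypergraphs via absorption, \emph{Graphs Combin.} 31 (2015).

\bibitem{LZ} A.~Lo and Y.~Zhao, Codegree Tur\'an density of complete $r$-uniform hypergraphs, \emph{SIAM J. Discrete Math.} 32 (2018).

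\bibitem{MS} A.~Martinsson and R.~Steiner, Random independent sets in triangle-free graphs, \emph{Forum Math. Sigma} 13 (2025).

\bibitem{Mo} R.~Montgomery, Fractional clique decompositions of dense graphs, \emph{Random Structures Algorithms} 54 (2019).

\bibitem{OD} R.~O'Donnell, \emph{Analysis of Boolean Functions}, Cambridge University Press, 2014.

\bibitem{Sh} J.~B.~Shearer, On a problem of Spencer, \emph{Combinatorica} 5 (1985).

\bibitem{Tr} J.~A.~Tropp, Freedman's inequality for matrix martingales, \emph{Electron. Commun. Probab.} 16 (2011).

\bibitem{YZ} J.~Yu and J.~Zhang, Random independent sets in triangle-free and linear Berge-$C_4$-free hypergraphs, arXiv:2610.06499.

\end{thebibliography}

\end{document}
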